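\documentclass[12pt,a4paper,oneside]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm, hyperref}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\id}{id}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}

\begin{document}

\title[Lipschitz constants of stable homotopy classes]{A universal bound for Lipschitz constants of stable homotopy classes of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We address a basic problem of quantitative topology: given a torsion class in a homotopy group of a sphere, find a representative with small Lipschitz constant. We show that every element of the $j$-th stable stem has a representative $S^{4j+9}\to S^{3j+9}$ whose Lipschitz constant is at most $2^{\mathrm{poly}(j)}$. We deduce that, once $n$ exceeds a fixed polynomial in $j$, every class in $\pi_{n+j}(S^n)$ contains a mapping with Lipschitz constant at most $10^4$.
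\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

\subsection{Setting}

We study Lipschitz mappings between unit spheres of high dimension. The main result says that the stable homotopy groups of spheres can be realized with uniformly bounded stretching.

\begin{theorem}
\label{mainth}
There is an absolute constant $A$ such that for all $j\geqslant 1$ and $n\geqslant Aj^A$, every element of $\pi_{n+j}(S^n)$ is represented by a mapping $S^{n+j}\to S^n$ with Lipschitz constant at most $10^4$.
\end{theorem}

Some lower bound on $n$ is necessary. An essential mapping $S^{n+j}\to S^n$ has Lipschitz constant at least $\sqrt{1+j/(n-1)}$ (see the Appendix), so $n$ has to grow at least linearly with $j$.

The theorem belongs to Gromov's program of comparing the homotopy class of a mapping with its metric complexity \cite{Gro78,Gro99}. In fixed dimensions this program has been very successful. Berdnikov \cite{Ber} proved that homotopic $L$-Lipschitz mappings $S^3\to S^2$ are joined by an $O(L)$-Lipschitz homotopy. Other bounds of this kind were obtained in \cite{CDMW,Man,BM}.

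These results describe the contribution of rational homotopy. Torsion is handled in each of them by choosing a representative, or a null-homotopy, for every item of some finite list. The price is a constant about which the proofs say nothing. The first question about such constants is the following.

\begin{question}
\label{quest}
How large a Lipschitz constant is needed to represent all torsion classes in $\pi_m(S^n)$, as a function of $m$ and $n$?
\end{question}

Earlier work treats either special classes or fixed dimensions.

\begin{itemize}
\item Classes given by formulas can be estimated directly; see \cite{PT} and the work of Olivier and Roitberg discussed there. The Hopf fibrations are optimal in their classes \cite{DGS}.
\item For a general torsion class no formula is available. Guth \cite[Section 1]{Guth} points out that little has been done on Lipschitz constants of such classes, and that there is no candidate for a minimizer.
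\item Simplicial representatives can be constructed algorithmically \cite{FFWZ}. Their size is bounded in terms of the size of the target complex, with the dimension held fixed.
\end{itemize}

We know of no earlier explicit bound valid for all classes of all stems. Most of this paper is devoted to such a bound. Write $\pi_j^s$ for the $j$-th stable stem.

\begin{theorem}
\label{expth}
There is an absolute constant $A$ such that for all $j\geqslant 1$, every element of $\pi_j^s$ is represented by a mapping $S^{4j+9}\to S^{3j+9}$ with Lipschitz constant at most $2^{Aj^A}$.
\end{theorem}

\begin{corollary}
\label{framed}
There is an absolute constant $A$ such that every element of $\pi_j^s$, $j\geqslant 1$, is represented by a framed PL manifold with at most $2^{Aj^A}$ simplices.
\end{corollary}

The single exponential is what puts Theorem~\ref{mainth} within polynomial range. A sphere of dimension $n$ has room for exponentially many cells of a fixed size, so a Lipschitz constant $L$ can be traded for polynomially many suspensions in $j$ and $\log L$.

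\subsection{Formalization of the techniques}

A simply connected space $Y$ with finite homotopy groups has a Postnikov model $Z$, which is a Kan complex with finitely many simplices in each dimension. This fact underlies Brown's computation of homotopy groups \cite{Bro} and the uniform bounds of Ferry and Weinberger \cite{FW}. In $Z$ every homotopy class is a single simplex. Thus the whole difficulty lies in returning from $Z$ to $Y$.

The model $Z$ is enormous, but we never need to count its simplices. What matters is how many of them are needed to fill a given boundary. We use the following dictionary.

\medskip
\begin{center}
\begin{tabular}{|p{6.4cm}|p{6.4cm}|}
\hline
{\bf Geometry} & {\bf Algebra}\\
\hline
Retraction of $Z$ onto $Y$ & Contraction $h$ of $C(Z,Y)$\\
\hline
Its Lipschitz constant & The $\ell^1$-norm of $h$\\
\hline
Attaching a Postnikov layer & An extension of chain complexes, in the stable range\\
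\hline
\end{tabular}
\end{center}
\medskip

\begin{itemize}
\item A $k$-invariant is a simplicial mapping, so it has norm one on chains, whatever cohomology class it represents. We need to know nothing else about it.
\item In the stable range the filling constant of a Postnikov stage depends \emph{linearly} on that of the previous stage. Hence polynomially many stages cost only one exponential.
\item It remains to fill cycles in one space $K(\F,q)$. Its simplices are families of configurations of exponentially many labelled points. We deform them efficiently into families with polynomially many points, by repeatedly halving the set of points.
\end{itemize}

The tools for this are classical. Explicit chain contractions for twisted products come from \cite{EM,Shih} and are the basis of effective homology \cite{RS}. The cell structure on configurations is that of Fox and Neuwirth \cite{FN}, and the use of functors on finite pointed sets is as in \cite{Pir}. Our contribution is to bound the norms singly exponentially in the dimension and to turn those bounds into Lipschitz constants.

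\subsection*{This paper and beyond}

To pass from Theorem~\ref{expth} to Theorem~\ref{mainth} we fold a large flat domain into a unit ball of higher dimension. Folding of this sort appears in Guth's suspension construction \cite{Guth}. We need constants independent of the dimension, and get them from a random trigonometric embedding. Such embeddings are used by Rahimi and Recht \cite{RR}, and are close to Gromov's immersions with small curvature \cite{Gro22}.

We have not tried to optimize $A$ or $10^4$. Question~\ref{quest} remains open outside the stable range, where the linear dependence mentioned above is lost. We also do not make explicit the constants in the theorems on homotopies quoted earlier.

\section{Overview}

Fix $j\geqslant 1$. Through Section~\ref{maps} we set
$$n=j+5,\qquad m=n+j,\qquad\text{so that}\qquad m+2<2(n-1).$$

A quantity is {\bf tame} if it is at most $2^{Aj^A}$ for an absolute constant $A$. A mapping or homotopy is tame if its Lipschitz constant is. We write $x\preceq y$ if $x$ is at most a tame multiple of $y$. A product of polynomially many (in $j$) tame factors with a common $A$ is tame. In each induction below, the factor lost at one step has such a common bound.

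We use these standard facts about the finite groups $\pi_i^s$, $i\geqslant 1$; see \cite[Chapter 3]{Rav}.

\begin{itemize}
\item There is no $p$-torsion in $\pi_i^s$ when $p>(i+3)/2$.
\item By the vanishing line of Adams and Liulevicius, a nonzero $p$-primary element of $\pi_i^s$ has Adams filtration at most $i+1$. So $p^{i+2}$ kills the $p$-component.
\item The reduced bar complex of the Steenrod algebra has dimension at most $4^t$ in internal degree $t$. So the $p$-component is generated by at most $(i+2)4^{2i+1}$ elements.
\end{itemize}

Fix a prime $p\leqslant j+3$ and put $N=p^{j+2}$; this number is tame. Let $Y$ be the following simplicial Moore space. Besides the base vertex it has nondegenerate $(n-1)$-simplices $e_1,\dots,e_{N-1}$ and $n$-simplices $t_1,\dots,t_{N-1}$, with
$$d_0t_i=e_1,\qquad d_1t_i=e_{i+1},\qquad d_2t_i=e_i .$$
Here $e_N$ and all other faces are the base point. Then $Y\simeq S^{n-1}\cup_N e^n$, and collapsing everything but $t_{N-1}$ gives the pinch map $Y\to\Delta^n/\partial\Delta^n$ onto the top cell.

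Chain complexes of simplicial sets are normalized and reduced, and are based by nondegenerate simplices. The norm $|c|$ of an integral chain is the sum of the absolute values of its coefficients. The key step is the following lemma.

\begin{lemma}
\label{main}
There is a simplicial set $Z\supset Y$, finite in each dimension and having only the base point in dimensions below $n-1$, such that:
\begin{enumerate}
\item the pair $(Z,Y)$ is $(m+1)$-connected;
\item every element of $\pi_m(Z)$ is represented by a simplicial mapping $\Delta^m/\partial\Delta^m\to Z$;
\item there are homomorphisms $h:C_q(Z,Y)\to C_{q+1}(Z,Y)$ of tame norm, for $q\leqslant m$, with $\partial h+h\partial=\id$.
\end{enumerate}
\end{lemma}

Sections~\ref{fill} and~\ref{em} prepare its proof, which is given in Section~\ref{proof}. In Section~\ref{maps} we use $h$ to push the skeleta of $Z$ into $Y$, one dimension at a time. Section~\ref{fold} contains the folding construction, and Section~\ref{final} puts everything together.

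\section{Filling constants}
\label{fill}

We consider based chain complexes over $\Z$ or $\F$. Over $\F$, the norm of a chain is its number of nonzero coefficients.

\begin{definition}
The {\bf filling constant} $\kappa(C)$ is the least $K\geqslant 1$ such that
\begin{itemize}
\item every boundary $b$ of degree $\leqslant m$ equals $\partial c$ with $|c|\leqslant K|b|$, and
\item every homology class of degree $\leqslant m+1$ contains a cycle of norm $\leqslant K$.
\end{itemize}
We call $C$ {\bf $K$-acyclic} if every cycle $z$ of degree $\leqslant m+1$ equals $\partial c$ with $|c|\leqslant K|z|$. For a simplicial set $B$, $\kappa(B)$ refers to its integral chains.
\end{definition}

\begin{lemma}
\label{ext}
Let $C'\subset C$ be a subcomplex spanned by part of the basis, let $C''=C/C'$, and let $\lambda\geqslant 1$ bound the norm of $\partial$ in degrees $\leqslant m+2$.
\begin{enumerate}
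\item We have $\kappa(C)\leqslant 5\lambda\,\kappa(C')\kappa(C'')$.
\item If $C'$ is $K'$-acyclic and $C''$ is $K''$-acyclic, with $K',K''\geqslant 1$, then $C$ is $3\lambda K'K''$-acyclic.
\item Let $f:C\to D$ and $g:D\to C$ be chain maps with $gf-\id=\partial H+H\partial$. If $f,g,H$ have norm $\leqslant\mu$ in degrees $\leqslant m+1$, where $\mu\geqslant1$, then $\kappa(C)\leqslant 2\mu^2\kappa(D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift chains of $C''$ to $C$ using the basis, and write $K'=\kappa(C')$, $K''=\kappa(C'')$ in (1). Given a boundary $b\neq 0$, fill it in $C''$ by a chain $x$ with $|x|\leqslant K''|b|$. The cycle $b-\partial x$ of $C'$ bounds in $C$. So it is homologous in $C'$ to $\partial y$, for a cycle $y$ of $C''$ with $|y|\leqslant K''$. Now $b-\partial x-\partial y$ is a boundary in $C'$ of norm at most $3\lambda K''|b|$, and we fill it there.

Given a homology class of $C$, represent its image in $C''$ by $y$ with $|y|\leqslant K''$. Fill $\partial y$ in $C'$ to correct $y$ to a cycle of $C$. The remaining difference comes from $C'$, and has a representative of norm $\leqslant K'$. This proves (1).

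For (2), fill first in $C''$ and then in $C'$. For (3), if $fb=\partial c$ then $b=\partial(gc-Hb)$, and if $y$ is homologous to $fz$ then $gy$ is homologous to $z$.
\end{proof}

The next lemma is where the stable range is used.

\begin{lemma}
\label{twist}
Let $F$ be a simplicial abelian group and $B$ a simplicial set, both having only the base point in dimensions below $n-1$.
\begin{enumerate}
\item For every principal twisted product $E=F\times_\tau B$ we have $\kappa(E)\preceq\kappa(F)\kappa(B)$.
\item We have $\kappa(F\times B)\preceq\kappa(F)+\kappa(B)$.
\item For simplicial mappings $u,v:B\to F$, the chain maps $(u+v)_*$ and $u_*+v_*$ are homotopic in degrees $\leqslant m+1$ by a homotopy of tame norm.
\end{enumerate}
\end{lemma}

\begin{proof}
The Eilenberg--Zilber contraction of the unreduced chains of $F\times B$ onto the tensor product consists of the Alexander--Whitney map, the shuffle map and a homotopy \cite{EM}. In degree $q$ each is a universal sum of $2^{O(q)}$ simplicial operators, so all three have tame norm in degrees $\leqslant m+2$. Since $m+2<2(n-1)$, the reduced tensor product in these degrees is $C(F)\oplus C(B)$. This gives (2), by Lemma~\ref{ext}(3). It also shows that the identity of $C(F\times F)$ is homotopic, with tame norm, to the sum of the projections onto the two axes. Precomposing with $(u,v)$ and postcomposing with addition gives (3).

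The differential of $E$ differs from that of $F\times B$ by an operator $\delta$ of norm $\leqslant 2$. It lowers the filtration by skeleta of $B$, while the contraction preserves this filtration. By the twisted Eilenberg--Zilber theorem \cite{Shih}, the chains of $E$ contract onto a twisted tensor product. The three new maps and the new differential are geometric series in $\delta$ and the old maps, with at most $q+2$ terms in degree $q$. So their norms are tame as well. In degrees $\leqslant m+2$ the reduced twisted tensor product has $C(F)$ as a subcomplex, with quotient $C(B)$. Now (1) follows from parts (1) and (3) of Lemma~\ref{ext}.
\end{proof}

\section{Eilenberg--MacLane spaces}
\label{em}

Fix $q$ with $n-1\leqslant q\leqslant m$ and let $X=\Delta^q/\partial\Delta^q$. The standard model of $K(\F,q)$ is the simplicial vector space $F$ spanned by the non-base simplices of $X$. We prove the following.

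\begin{proposition}
\label{emprop}
The filling constant $\kappa(F)$ is tame.
\end{proposition}

The space $F$ has doubly exponentially many simplices in the dimensions we need, so counting them is not enough. Until the last step of the proof all chains have coefficients in $\F$.

\subsection{Two cell structures on configurations}

Realize $\Delta^q$ as $\{0\leqslant x_1\leqslant\dots\leqslant x_q\leqslant 1\}$. For a finite set $T$, a point of $X^T$ is a tuple $(x^t)_{t\in T}$ in which each $x^t$ is either the base point or an interior point of $\Delta^q$.

\begin{itemize}
\item An open {\bf simplex} of $X^T$ is specified by saying which $x^t$ are at the base point, and by the weak ordering of all coordinates $x^t_i$ of the others.
\item An open {\bf Fox--Neuwirth cell} is specified by saying which $x^t$ are at the base point, and how each pair of the others compares lexicographically. That is, either the two are equal, or we record the first coordinate in which they differ and which one is larger there.
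\end{itemize}

Each Fox--Neuwirth cell is a relatively open convex polytope and a union of open simplices. Its frontier lies in cells of smaller dimension, so these cells form a CW structure. If a cell has $r\geqslant 1$ distinct non-base points, its dimension is at least $q+r-1$. Indeed, in lexicographic order the first point contributes $q$ parameters and each later point at least one.

Let $K(T)$ be the reduced chain complex of $X^T$. Let $P(T)\subset K(T)$ be the Fox--Neuwirth cellular complex, embedded by subdivision. A partially defined map $\varphi$ from $T'$ to $T$ induces $\varphi^*:X^T\to X^{T'}$, where the entries on which $\varphi$ is undefined go to the base point. This mapping is simplicial and takes cells onto cells. So it does not increase norms in $K$, and it preserves $P$.

Both cell structures have the following properties, with bounds independent of $T$.
\begin{enumerate}
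\item[(a)] Every cell other than the base point has dimension at least $q$.
\item[(b)] Forgetting some of the entries maps a cell onto a cell of the same or smaller dimension.
\item[(c)] The closure of a cell of dimension $\leqslant m+2$, or of a product of two such cells, contains a tame number of simplices.
\end{enumerate}
For simplices (c) is clear. For Fox--Neuwirth cells it holds because such a cell has at most $m+2$ distinct points, and $X^r$ has a tame number of simplices when $r\leqslant 2m+4$.

\begin{lemma}
\label{cross}
Let $T=T_1\sqcup T_2$. The complexes
$$K(T)/\big(K(T_1)+K(T_2)\big)\qquad\text{and}\qquad P(T)/\big(P(T_1)+P(T_2)\big),$$
each based by its own cells, are $K_0$-acyclic for a tame $K_0$ independent of $T$.
\end{lemma}

\begin{proof}
The argument is the same in both cases. The complex is the cellular complex of $X^{T_1}\wedge X^{T_2}$, for a subdivision of the product cell structure. Filter it by the skeleta of the product structure. The $s$-th quotient is a direct sum over pairs of non-base cells $e_1,e_2$ with $\dim e_1+\dim e_2=s$. Each summand is the reduced cellular complex of a subdivided $s$-sphere. By (a) we have $s\geqslant 2q>m+1$, so the summand is exact in degrees $\leqslant m+1$.

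By (b), a summand has cells of dimension $\leqslant m+2$ only if $\dim e_1,\dim e_2\leqslant m+2$. In that case it has a tame number of cells by (c). Over $\F$ the norm of any chain is at most the number of cells, so the summand is acyclic with a tame constant. The same then holds for the direct sum. Only the quotients with $s\leqslant 2m+4$ matter, and the differential has tame norm by (c). Apply Lemma~\ref{ext}(2) at most $2m+4$ times.
\end{proof}

\begin{lemma}
\label{halve}
Let $|T|\leqslant 2^{m+1}$. If $z\in K(T)$ has degree $\leqslant m+1$ and $\partial z\in P(T)$, then there is $c\in K(T)$ with $z-\partial c\in P(T)$ and $|c|\preceq|z|$.
\end{lemma}

\begin{proof}
If $|T|\leqslant 1$ then $P(T)=K(T)$. Otherwise split $T$ into two nearly equal parts $T_1,T_2$. Distinct cells have disjoint sets of top simplices, so the norm of $\partial z$ in the cell basis is at most its simplicial norm. By Lemma~\ref{cross} and (c), there is $u\in P(T)$ with $|u|\preceq|z|$ and $\partial(z-u)\in P(T_1)+P(T_2)$. By Lemma~\ref{cross} again,
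$$z-u=\partial c_0+z_1+z_2,\qquad z_i\in K(T_i),\qquad |c_0|+|z_1|+|z_2|\preceq|z|.$$
Since $K(T_1)\cap K(T_2)=0$, we have $\partial z_i\in P(T_i)$. Repeat the procedure for $z_1$ and $z_2$. The recursion has depth at most $m+1$, and each level loses one tame factor.
\end{proof}

\subsection{Proof of Proposition~\ref{emprop}}

{\bf Step 1: a natural deformation.} For every $T$ and every simplex $x$ of $X^T$ of dimension $a\leqslant m+1$, degenerate or not, we construct $Hx\in K_{a+1}(T)$. It will have tame norm, commute with all $\varphi^*$, and satisfy
\begin{equation}
\label{deform}
x-\partial Hx-\sum_i(-1)^iH(d_ix)\in P(T).
\end{equation}

Let $T_a$ be the set of non-base $a$-simplices of $X$, so $|T_a|\leqslant 2^a$. Let $\iota_a$ be the tautological $a$-simplex of $X^{T_a}$. Every $a$-simplex of every $X^T$ is $\varphi^*\iota_a$ for a unique $\varphi$, so it suffices to define $H\iota_a$.

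By induction on $a$, the chain $z=\iota_a-\sum(-1)^iH(d_i\iota_a)$ has boundary in $P(T_a)$. Let $H\iota_a$ be the chain $c$ given by Lemma~\ref{halve}. The norm of $H$ grows by a tame factor in each of the $m+2$ degrees, and so it stays tame.

\medskip
{\bf Step 2: passing to $F$.} A labelling $\ell\in\F^T$ gives a simplicial mapping $\ell_*:X^T\to F$, $x\mapsto\sum\ell_tx^t$. Every $a$-simplex of $F$ is $\ell_*\iota_a$ for a unique labelling of $T_a$. Put $H(\ell_*\iota_a)=\ell_*H\iota_a$. A composite $\ell_*\varphi^*$ is again given by a labelling, so $H\ell_*=\ell_*H$ for all $T$ and $\ell$.

This defines $H$ on unnormalized chains of $F$. The normalized complex embeds in the unnormalized one by the usual chain section, of norm $\leqslant 2^a$ in degree $a$. Precomposing with this section, we obtain an operator $H$ of tame norm on $C(F;\F)$.

By \eqref{deform}, in degrees $\leqslant m+1$ the chain map $\rho=\id-\partial H-H\partial$ takes values in the span of the chains $\ell_*e$, where $e$ is a Fox--Neuwirth cell. Such a cell has at most $m+1$ distinct points. So the image of $\rho$ involves only simplices of $F$ that are linear combinations of at most $m+1$ simplices of $X$. There are a tame number of these. Thus $|\rho c|$ is tame for \emph{every} chain $c$ of degree $\leqslant m+1$.

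A cycle $z$ is homologous to $\rho z$, and a boundary $b=\partial c$ equals $\partial(\rho c+Hb)$. Hence $C(F;\F)$ has tame filling constant.

\medskip
{\bf Step 3: integer coefficients.} Multiplication by $p$ on $F$ is the constant mapping. By Lemma~\ref{twist}(3), applied $p-1$ times, $p\cdot\id=\partial G+G\partial$ on integral chains of degree $\leqslant m+1$, with $G$ of tame norm.

Let $b$ be an integral boundary of degree $\leqslant m$. Fill it modulo $p$ and lift the filling, using coefficients in $[0,p)$. This gives $b=\partial c+pb'$ with $|c|,|b'|\preceq|b|$. Here $b'$ is a cycle, so $b=\partial(c+Gb')$.

Let $z$ be an integral cycle of degree $\leqslant m+1$. Lifting a small representative modulo $p$, write $z=y+\partial u+pv$ with $|y|$ tame. Then $\partial v=-\partial y/p$ is a boundary of tame norm. By the previous paragraph, $\partial v=\partial v'$ with $|v'|$ tame. The cycle $y+pv'$ is homologous to $z$, because $p(v-v')=\partial G(v-v')$. \qed

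\begin{corollary}
\label{vector}
If $V$ is an $\F$-vector space of tame dimension and $n-1\leqslant q\leqslant m$, then $\kappa(K(V,q))$ is tame.
\end{corollary}

\begin{proof}
Split $V$ into two nearly equal summands and apply Lemma~\ref{twist}(2). After $\lceil\log_2\dim V\rceil$ rounds we reach Proposition~\ref{emprop}, and the number of rounds is polynomial in $j$.
\end{proof}

\section{Proof of the main lemma}
\label{proof}

We now prove Lemma~\ref{main}. In $C(Y)$ we have
$$ie_1-e_i=\partial(t_1+\dots+t_{i-1})\qquad\text{for }1\leqslant i\leqslant N.$$
It follows that $\kappa(Y)\leqslant 2N$.

For $q\leqslant m$ the group $\pi_q(Y)$ is stable. It is an extension of the $N$-torsion subgroup of $\pi^s_{q-n}$ by $\pi^s_{q-n+1}/N$. Thus it is killed by $N^2$ and has a tame number of generators.

Refine the Postnikov tower of $Y$, up to dimension $m$, by the subgroups $p^i\pi_q(Y)$. We get a tower of at most $2(j+2)^2$ principal fibrations, with fibers $K(V,q)$ as in Corollary~\ref{vector}. Realize each as a principal twisted product, using any cocycle that represents its $k$-invariant \cite[Chapter V]{May}.

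The top of the tower is a Kan complex $Q$, finite in each dimension and having only the base point in dimensions below $n-1$. There is an $(m+1)$-connected simplicial mapping $Y\to Q$. By Lemma~\ref{twist}(1) and Corollary~\ref{vector}, each stage multiplies the filling constant by a tame factor. Hence $\kappa(Q)$ is tame.

Let $Z$ be the reduced mapping cylinder of $Y\to Q$. It deformation retracts simplicially onto $Q$, so properties (1) and (2) hold. By Lemma~\ref{ext}(3), $\kappa(Z)$ is tame.

Let $z\neq 0$ be a cycle of $C(Z,Y)$ of degree $\leqslant m$, lifted to $C(Z)$. The inclusion $Y\subset Z$ is an isomorphism on homology in these degrees. So $\partial z=\partial u$ for a chain $u$ of $Y$ with $|u|\preceq|z|$, and $z-u$ is homologous to a cycle $y$ of $Y$ of tame norm. Filling $z-u-y$ in $Z$, we find a relative chain $c$ with $\partial c=z$ and $|c|\preceq|z|$.

Define $h$ by induction on the degree: for a simplex $\sigma$, let $h\sigma$ be such a filling of the relative cycle $\sigma-h\partial\sigma$. The norm grows by a tame factor in each degree, which proves (3). \qed

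\section{From chains to mappings}
\label{maps}

The spaces in this section are glued from convex bodies. We use the $\ell^1$ metric on simplices, the Euclidean metric on unit balls and intervals, and the sum metric on products. A glued space gets the largest pseudometric for which the maps from its pieces are $1$-Lipschitz. So Lipschitz bounds can be checked piece by piece, and they survive suspension. Mappings and homotopies are pointed, and $\Sigma$ is the reduced suspension.

Put $\Sph^r=D^r/\partial D^r$. Simplices of dimension $O(j)$, and their products with cubes of dimension $O(j)$, are tamely biLipschitz to balls; we identify them with balls in this way. There are degree one mappings
\begin{equation}
\label{round}
S^r\to\Sph^r\qquad\text{and}\qquad \Sph^r\to S^r
\end{equation}
with Lipschitz constants $1$ and $\pi$. The first projects a hemisphere onto the ball and collapses the other hemisphere. The second is the rescaled exponential map.

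We begin with Hopf's degree theorem, keeping track of the dimension.

\begin{lemma}
\label{hopf}
Let $2\leqslant r\leqslant m+1$. A tame mapping $u$ from $\Sph^r$ to a finite wedge of copies of $\Sph^r$ that is zero on reduced homology has a tame null-homotopy.
\end{lemma}

\begin{proof}
Let $\Lambda\geqslant 1$ be a tame Lipschitz bound for $u$, and extend $u$ to $\R^r$ by the base point. Write $|u|$ for the distance to the center of the relevant summand. Triangulate $\R^r$ by the standard subdivision of a cubical grid, with simplices of diameter $1/(10\Lambda)$. A tame number of them meet $D^r$. A simplex containing a point with $|u|\leqslant 1/2$ maps into one open ball, where we can form the affine interpolation $u^{\rm lin}$. It is within $1/10$ of $u$. Deform $u$ linearly to $u+\psi(|u|)(u^{\rm lin}-u)$, where $\psi$ is a Lipschitz cutoff equal to $1$ below $1/3$ and to $0$ above $1/2$. The new mapping is tame, and it is piecewise affine over the ball of radius $1/5$ in each summand.

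The affine images of the $(r-1)$-faces lie in a tame number of hyperplanes. By a volume count, the ball of radius $1/5$ contains a ball $U$ of inverse-tame radius that misses them all. Postcompose with the homotopy that expands $U$ to the whole unit ball in each summand. Now $u$ is the base point outside a tame number of disjoint ellipsoids. On each of them it has the form $x\mapsto A_i(x-x_i)$, into one summand, with $\|A_i^{\pm1}\|$ tame.

The ellipsoids contain balls of a common inverse-tame radius $10\varepsilon$ about the points $x_i$. Scale each $A_i$ up until its singular values exceed $1/\varepsilon$. Then use the polar decomposition and a geodesic in $SO(r)$ to deform it to $1/\varepsilon$ times either the identity or the reflection in the first coordinate. The support stays in the $\varepsilon$-ball about $x_i$.

All degrees vanish, so the $\varepsilon$-balls come in pairs that map to the same summand with opposite signs. For one pair at a time, move one ball along a path of bounded length, avoiding the others, until it is the mirror image of its partner. Then cancel the two by sliding them into the mirror. This concatenates a tame number of tame homotopies.
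\end{proof}

\begin{lemma}
\label{coext}
Let $W$ be obtained from $B$ by attaching cells of one dimension along tame mappings. Let $g:W'\to W$ be tame, and suppose its composite with $W\to W/B$ has a tame null-homotopy. Then $\Sigma g$ is homotopic to a tame mapping $\Sigma W'\to\Sigma B\subset\Sigma W$.
\end{lemma}

\begin{proof}
Slide $B$ up the cone $CB$. Extend this homotopy over the cells of $W$ by the standard Lipschitz retraction of $D\times[0,1]$ onto $D\times 0\cup\partial D\times[0,1]$. We obtain a tame homotopy from the inclusion $W\to W\cup CB$ to a mapping that factors through $W/B$. Hence $g$ has a tame null-homotopy in $W\cup CB$, that is, a tame mapping of pairs
$$(CW',W')\to(W\cup CB,W).$$
Passing to quotients gives a tame mapping $\Sigma W'\to\Sigma B$. By naturality of the connecting map of a pair, its composite with $\Sigma B\subset\Sigma W$ is homotopic to $\Sigma g$.
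\end{proof}

Let $Z_q$ be the union of $Y$ and the $q$-skeleton of $Z$. In particular $Z_{n-2}=Y$.

\begin{proposition}
\label{push}
For $n-1\leqslant q\leqslant m$ there is a tame mapping $\Sigma^2Z_q\to\Sigma^2Z_{q-1}$ that is homotopic in $\Sigma^2Z$ to the inclusion.
\end{proposition}

\begin{proof}
We realize the operators $-\partial h$ and $-h\partial$ on $C_q(Z,Y)=H_q(Z_q,Z_{q-1})$ by tame self-mappings of $Z_q$ that are null-homotopic in $Z$. A chain of tame norm is realized by a tame mapping from a sphere to a wedge of spheres: use one small ball for each of its terms.

Let $\tau$ run over the $(q+1)$-cells of $(Z,Y)$, and set
$$a:\ Z_q\to Z_q/Z_{q-1}\to\bigvee_\tau\partial D^{q+1}\to Z_q .$$
The middle mapping has matrix $-h$, and the last one consists of the attaching maps. Then $a$ is tame, constant on $Z_{q-1}$ and null-homotopic in $Z$. It induces $-\partial h$.

Let $\sigma$ run over the $q$-cells of $(Z,Y)$, and let $E=\bigvee_\sigma D^q$, wedged at boundary points. Consider the tame mapping
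$$Z_{q-1}\to Z_{q-1}/Z_{q-2}\to\bigvee_\sigma\partial D^q\subset E,$$
whose second arrow has matrix $-h$. Extend it over each $q$-cell by coning to the wedge point of $E$. The extension is tame, since the balls are convex. Compose it with the characteristic map $E\to Z_q$ to get $b:Z_q\to Z_q$. Then $b$ preserves $Z_{q-1}$ and induces $-h\partial$. It is null-homotopic because $E$ is contractible.

Add in the suspension coordinate to form
$$g=\id+\Sigma a+\Sigma b:\ \Sigma Z_q\to\Sigma Z_q .$$
This mapping is tame, preserves $\Sigma Z_{q-1}$, and is homotopic in $\Sigma Z$ to the inclusion. On the wedge of spheres $\Sigma Z_q/\Sigma Z_{q-1}$ it induces a mapping with matrix $\id-\partial h-h\partial=0$. By Lemma~\ref{hopf}, applied to each sphere, the induced mapping has a tame null-homotopy. Now apply Lemma~\ref{coext} to $g$.
\end{proof}

\section{Folding}
\label{fold}

This section is independent of the previous ones. In it, $C$ denotes absolute constants.

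\begin{proposition}
\label{foldprop}
Let $f:\Sph^k\to\Sph^l$ be pointed and $L$-Lipschitz, with $L\geqslant 2$. For some $t\leqslant C(k^4+k\log L)$, the class of $\Sigma^tf$ contains a $10^4$-Lipschitz mapping of unit spheres $S^{k+t}\to S^{l+t}$.
\end{proposition}

\begin{proof}
Rescale $f$ to a $1$-Lipschitz mapping $\R^k\to\Sph^l$ that is the base point outside the ball of radius $L$.

\medskip
{\bf Choice of frequencies.} For some $M\leqslant C(k^4+k\log L)$ there are $\omega_1,\dots,\omega_M\in\R^k$ with the following properties, where $\mathbb{E}$ denotes the average over them:
\begin{enumerate}
\item $\big|\mathbb{E}\langle\omega,w\rangle^2-|w|^2\big|\leqslant|w|^2/100$ for all $w$;
\item $\mathbb{E}\langle\omega,w\rangle^4\leqslant 4|w|^4$ for all $w$;
\item $\big|\mathbb{E}\cos\langle\omega,w\rangle-e^{-|w|^2/2}\big|\leqslant 1/100$ for $|w|\leqslant 2L+2$.
\end{enumerate}
Indeed, take independent standard Gaussian vectors. The empirical second and fourth moment tensors have mean square error at most $Ck^4/M$ in the Frobenius norm. So (1) and (2) hold with probability at least $0.9$ when $M\geqslant Ck^4$. Given (1), both functions in (3) are $1.01$-Lipschitz. It therefore suffices to check (3), with error $1/200$, on a $1/600$-net of at most $(CL)^k$ points. By Hoeffding's inequality this holds with probability at least $0.9$ when $M\geqslant Ck\log L$.

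\medskip
{\bf The embedding.} Put $t=2M$ and define
$$e(u)=M^{-1/2}\big(e^{i\langle\omega_1,u\rangle},\dots,e^{i\langle\omega_M,u\rangle}\big)\in\mathbb{C}^M=\R^t .$$
Let $E(u):\R^k\to\R^t$ be the derivative of $e$. By (1), $\|E(u)\|\leqslant 1.01$, and $E(u)^TE(u)$ is within $1/100$ of the identity. By (2) and the Cauchy--Schwarz inequality, $\|E(u')-E(u)\|\leqslant 2|u'-u|$. On the convex set
$$\Omega=\{|u|<L+1\}\times\{|v|<1/100\}\subset\R^k\times\R^t$$
define
$$\Phi(u,v)=\big(e(u)+v,\ E(u)^Tv\big)\in\R^t\times\R^k .$$
Its image lies in the ball of radius $2$.

Take two points of $\Omega$ with difference $(w,y)$, and let $(a,b)$ be the difference of their images. Let $E$ be the derivative of $e$ at the first point. If $|w|\leqslant 1/4$, then
$$|a-Ew-y|\leqslant|w|^2,\qquad |b-E^Ty|\leqslant|w|/50 .$$
So $|E^Ta-b-E^TEw|\leqslant 0.28|w|$, and this gives
\begin{equation}
\label{inverse}
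|w|\leqslant\tfrac32(|a|+|b|),\qquad |y|\leqslant 3(|a|+|b|).
\end{equation}
If $|w|\geqslant 1/4$, then (3) gives
$$|e(u+w)-e(u)|^2\geqslant 2\big(1-e^{-1/32}-1/100\big)\geqslant 0.04,$$
so $a\neq 0$. Thus $\Phi$ is injective. By invariance of domain it is an open embedding, and \eqref{inverse} bounds its inverse locally.

\medskip
{\bf The mapping.} Define $g:\R^{t+k}\to\Sph^{l+t}$ by
$$g(\Phi(u,v))=(f(u),200v)$$
when the right side is a point of the open unit ball, and by the base point everywhere else. Then $g$ is continuous and supported in a compact subset of $\Phi(\Omega)$. By \eqref{inverse} it is locally $851$-Lipschitz wherever it avoids the base point. Hence it is $851$-Lipschitz.

The collapse of the one-point compactification of $\R^{t+k}$ onto that of $\Phi(\Omega)$ has degree $\pm1$. So $g$ represents $\pm\Sigma^tf$, and a reflection corrects the sign. Rescale the ball of radius $2$ to the unit ball and compose with the mappings \eqref{round}. The resulting Lipschitz constant is at most $2\pi\cdot851<10^4$.
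\end{proof}

\section{Proof of the main theorem}
\label{final}

\begin{proof}[Proof of Theorem~\ref{expth}]
An element of $\pi_j^s$ is a sum of at most $j+3$ primary components, and a sum of this many tame mappings is tame. So let $\alpha$ be $p$-primary, with $p\leqslant j+3$. Again put $n=j+5$ and $m=2j+5$.

Since $N\alpha=0$, the stable exact sequence of the Moore space lifts $\alpha$ through the pinch map to a class $\tilde\alpha\in\pi_m^s(Y)=\pi_m(Y)$. By Lemma~\ref{main}(2), its image in $\pi_m(Z)$ is represented by a simplicial mapping $z:\Delta^m/\partial\Delta^m\to Z_m$, which is $1$-Lipschitz.

Put $c=2(j+2)$. Compose suitable suspensions of the $j+2$ mappings of Proposition~\ref{push}, for $q=m,m-1,\dots,n-1$. This gives a tame mapping $R:\Sigma^cZ_m\to\Sigma^cY$ that is homotopic in $\Sigma^cZ$ to the inclusion. The classes of $R\circ\Sigma^cz$ and $\Sigma^c\tilde\alpha$ agree in $\pi_{m+c}(\Sigma^cZ)$. By Lemma~\ref{main}(1) they agree in $\pi_{m+c}(\Sigma^cY)$.

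Composing with the suspended pinch map, we get a tame representative $\Sph^{m+c}\to\Sph^{n+c}$ of $\alpha$. Here $m+c=4j+9$ and $n+c=3j+9$. Finally, pass to round spheres by \eqref{round}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{framed}]
The first paragraph of the proof of Lemma~\ref{hopf} does not use equality of the dimensions. Apply it to the tame mapping $\Sph^{4j+9}\to\Sph^{3j+9}$ just constructed. The preimage of a generic point near the center is a closed framed PL $j$-manifold representing the given class. It is a union of affine slices of a tame number of simplices. Each slice has a tame number of flags of faces, so the barycentric subdivision has a tame number of simplices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainth}]
Apply Proposition~\ref{foldprop} to the same mapping $\Sph^{4j+9}\to\Sph^{3j+9}$. The logarithm of its Lipschitz constant is bounded by a polynomial in $j$, and hence so is $t$. We obtain a $10^4$-Lipschitz representative $S^{n_0+j}\to S^{n_0}$ of the given stable class, with $n_0\leqslant Aj^A$.

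Suspension of a mapping between round spheres preserves any Lipschitz bound that is at least $1$. This gives representatives for all $n\geqslant n_0$. Since $n_0\geqslant j+2$, we have $\pi_{n+j}(S^n)=\pi_j^s$ for all these $n$.
\end{proof}

\section*{Appendix}

We recall why Theorem~\ref{mainth} needs $n$ to grow with $j$. The argument is the standard one of Eells and Sampson \cite{ES}. Let $m>n\geqslant 2$, and let $f:S^m\to S^n$ be $L$-Lipschitz with
$$L^2<\frac{m-1}{n-1}.$$
We show that $f$ is null-homotopic. Smoothing increases $L$ arbitrarily little, so we may assume that $f$ is smooth.

Along the harmonic map heat flow, the energy density $e=|df|^2$ satisfies the Bochner inequality
$$(\partial_t-\Delta)e\leqslant 2e\Big(\frac{n-1}{n}\,e-(m-1)\Big).$$
Initially $e\leqslant nL^2$, so the expression in parentheses is negative. By the maximum principle, $\sup e$ decays exponentially and the flow exists for all time. The mapping eventually fails to be surjective, and so it is null-homotopic.

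Thus an essential mapping $S^{n+j}\to S^n$ with Lipschitz constant at most $L$ can exist only if $j\leqslant(L^2-1)(n-1)$.

\end{document}
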